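\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\OO}{\mathcal O}
\newcommand{\D}{\mathscr D}
\newcommand{\e}{{\rm e}}
\newcommand{\ii}{{\rm i}}
\newcommand{\dd}{{\rm d}}
\newcommand{\kk}{{\bf k}}
\newcommand{\LL}{\Lambda}
\newcommand{\off}{{\rm off}}
\newcommand{\HS}{{\rm HS}}
\newcommand{\supp}{\operatorname{supp}}
\def\<{\langle}
\def\>{\rangle}

\title{\bf Exponential Mixing for 2D Navier--Stokes Equations with Bernoulli Kicks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The density assumption on the noise is removed from the mixing theorem for the randomly kicked 2D Navier--Stokes equations, when the amplitudes of the kicks decay like a power. The viscosity is arbitrary, the domain is smooth and bounded, and the Fourier coefficients of the kicks are any independent, uniformly bounded random variables with variances bounded below. The two-step Markov operator is shown to be compact on a H\"older space, so that there are finitely many ergodic measures. Under the usual accessibility condition, the invariant probability measure is unique and exponentially mixing. This applies in particular to coefficients with values in $\{0,1\}$, and any finite set of modes may be left unforced.
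\end{abstract}

\section{Introduction}

The ergodic theory of the kicked Navier--Stokes equations goes back to \cite{KS00}. Let $S$ be the time-$T$ map of the 2D Navier--Stokes flow, and let $(e_j)_{j\ge1}$ be the eigenbasis of the Stokes operator. The model is the Markov chain
\begin{equation}\label{chain}
u_k=S(u_{k-1})+\eta_k,\qquad \eta_k=\sum_{j\ge1}b_j\xi_{jk}e_j,\qquad k\ge1,
\end{equation}
where the $\xi_{jk}$ are independent bounded random variables. If their laws have sufficiently regular densities and contain $0$ in their supports, and if enough low modes are forced, then the chain is exponentially mixing; see \cite{KPS,MY} and the monograph \cite{KS12}. The theory now covers Gaussian kicks \cite{BKL}, noises that are degenerate in Fourier space \cite{HM,KNS,CXZ} or in physical space \cite{Sh,LXZ}, general parabolic systems \cite{KZ}, and noises with memory \cite{GK}.

Outside contractive regimes, these results require the noise to have densities in suitable directions. A small difference between two initial states is compensated by a small shift of the noise, and the density ensures that the shift changes the law of the noise only slightly. When the $\xi_{jk}$ are Bernoulli variables, this argument is not available: each finite-dimensional Fourier projection of $\eta_k$ takes finitely many values, so its law is singular with respect to its small non-zero translates. Random diffeomorphisms with discrete laws have been treated in finite dimensions under expansion and irreducibility conditions, see \cite{BR,DDZ}. As far as we know, it has remained open whether \eqref{chain} mixes at arbitrary viscosity when the coefficients are discrete.

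Our purpose is to answer this question for amplitudes with power decay. We assume that
$$|b_j|=j^{-s+o(1)}\ \text{ for some } s>\tfrac12,\qquad |\xi_{jk}|\le1,\qquad \inf_j{\rm Var}(\xi_{jk})>0.$$
The range $s>\frac12$ consists of all powers for which $(j^{-s})$ is square summable. By Theorem \ref{main} below, the chain then has finitely many ergodic measures. If there is no deterministic force and $0$ belongs to the support of each $\xi_{jk}$, it is exponentially mixing. No restriction is put on the viscosity, the period or the size of the kicks.

The missing regularity of the noise is supplied by the nonlinearity. Consider the modes whose eigenvalues lie in $[\LL,2\LL]$. They are dissipated in a time of order $\LL^{-1}$, but during this time their Reynolds stress acts on the rest of the flow. The result is a quadratic form in about $\LL$ independent variables. We prove that this form has large rank, even after its diagonal is deleted, in each direction which the linearized flow does not contract strongly. Its law is therefore nearly invariant under small shifts, when observed at a resolution finer than the shift. The band is chosen according to the distance between the two initial states.

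Several earlier ideas are involved. The use of a continuity estimate with a small Lipschitz remainder in place of the strong Feller property comes from \cite{HM}. The transfer of Gaussian noise from high to low modes by a nonlinearity was studied in \cite{EH}. That infinite sums of discrete variables can have smooth laws is classical \cite{JW}, and we estimate characteristic functions by the symmetrization method of \cite{Go}.

In Section 2, ergodic properties are deduced from a two-term H\"older estimate on a general compact space. Section 3 proves this estimate for kicked systems whose Hessian is non-degenerate, and Section 4 treats the Navier--Stokes equations. The required bounds on the linearized equations are proved in the Appendix. Throughout, $c$ and $C$ denote positive constants which may vary from line to line.

\section{Applications of a two-term H\"older estimate}

Let $(K,\rho)$ be a compact metric space. For $\gamma\in(0,1]$ and a function $f$ on $K$, put
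$$[f]_\gamma=\sup_{x\ne y}\frac{|f(x)-f(y)|}{\rho(x,y)^\gamma}.$$
Let $C^\gamma(K)$ be the Banach space with norm $\|f\|_{C^\gamma}=\|f\|_\infty+[f]_\gamma$. Let $P$ be a Markov operator on $K$, with $k$-step transition probabilities $P^k(x,\cdot)$.

\begin{defn}
We say that $P$ satisfies a two-term H\"older estimate of order $\gamma\in(0,1)$ if it is bounded on $C^\gamma(K)$ and, for all real Lipschitz functions $f$,
\begin{equation}\label{TH}
|P^2f(x)-P^2f(y)|\le C\rho(x,y)^\gamma\|f\|_\infty+C\rho(x,y)^{1+\gamma}[f]_1,\qquad x,y\in K.
\end{equation}
\end{defn}

The following consequences are obtained by the classical spectral method of \cite{IM}.

\begin{thm}\label{T2}
Let $P$ satisfy a two-term H\"older estimate of order $\gamma$.
\begin{enumerate}
\item[{\bf(1)}] {\bf(Compactness)} The operator $P^2$ is compact on $C^\gamma(K)$. For every $q\in(0,1)$ there is $C_q>0$ such that, for real $f\in C^\gamma(K)$,
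\begin{equation}\label{LY}
[P^{2k}f]_\gamma\le q^k[f]_\gamma+C_q\|f\|_\infty,\qquad k\ge1.
\end{equation}
\item[{\bf(2)}] {\bf(Finiteness)} The set of ergodic invariant probability measures is non-empty and finite. Their supports are disjoint.
\item[{\bf(3)}] {\bf(Exponential mixing)} Suppose that there is $\hat x\in K$ such that, for every $x\in K$, some sequence $x_k\in\supp P^k(x,\cdot)$ converges to $\hat x$. Then the invariant probability measure $\mu$ is unique, and
$$\|P^kf-\mu(f)\|_{C^\gamma}\le C\e^{-ck}\|f\|_{C^\gamma},\qquad k\ge0,\ f\in C^\gamma(K).$$
\end{enumerate}
\end{thm}

\begin{proof}
{\bf(1)} For real $f\in C^\gamma(K)$ and $\varepsilon>0$, let
$$f_\varepsilon(x)=\inf_{y\in K}\{f(y)+[f]_\gamma\varepsilon^{\gamma-1}\rho(x,y)\}.$$
Then $\|f_\varepsilon\|_\infty\le\|f\|_\infty$, $\|f-f_\varepsilon\|_\infty\le\varepsilon^\gamma[f]_\gamma$ and $[f_\varepsilon]_1\le\varepsilon^{\gamma-1}[f]_\gamma$. Applying \eqref{TH} to $f_\varepsilon$ with $\varepsilon=\rho(x,y)^{1+\gamma}$, we get
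$$|P^2f(x)-P^2f(y)|\le C\rho(x,y)^\gamma\big(\|f\|_\infty+\rho(x,y)^{\gamma^2}[f]_\gamma\big).$$
We use this when $\rho(x,y)$ is small, and the bound $2\|f\|_\infty$ otherwise. This gives \eqref{LY} for $k=1$, and the general case follows by iteration.

A bounded sequence in $C^\gamma(K)$ has a uniformly convergent subsequence $(f_n)$. By \eqref{LY}, $\limsup_{n,m\to\infty}[P^2(f_n-f_m)]_\gamma\le Cq$ for every $q$. Hence $(P^2f_n)$ converges in $C^\gamma(K)$.

{\bf(2)} Existence follows from the Feller property and the compactness of $K$. Let $\mu$ be ergodic and $f\in C^\gamma(K)$. The averages $n^{-1}\sum_{k<n}P^kf$ converge $\mu$-a.e.\ to $\mu(f)$, and they are equicontinuous by \eqref{LY}. So they converge to $\mu(f)$ at every point of $\supp\mu$. Distinct ergodic measures thus have disjoint supports, and are linearly independent in the dual of $C^\gamma(K)$. They are fixed by the adjoint of the compact operator $P^2$, so their number is finite.

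{\bf(3)} Let $\mu$ be an invariant probability measure. Consider $P$ on the invariant subspace of complex functions $f\in C^\gamma(K)$ with $\mu(f)=0$. Since $P^2$ is compact, the non-zero spectrum consists of eigenvalues, which can accumulate only at $0$ and have modulus at most $1$.

Suppose that $Pf=\lambda f$ with $|\lambda|=1$ and $0\ne f\in C^\gamma(K)$. Choose $x$ with $|f(x)|=\|f\|_\infty$. Then $f=\lambda^kf(x)$ on $\supp P^k(x,\cdot)$, so that $\lambda^kf(x)\to f(\hat x)$. Hence $\lambda=1$ and $|f(\hat x)|=\|f\|_\infty$. The same argument applied to $f-f(\hat x)$ shows that $f$ is constant, so $\mu(f)\ne0$. The spectral radius on our subspace is therefore less than $1$. This proves the estimate, which implies uniqueness.
\end{proof}

\section{Kicked systems with non-degenerate Hessian}

Let $(H,\<\cdot,\cdot\>,|\cdot|)$ be a real Hilbert space with an orthonormal basis $(e_j)_{j\ge1}$. Let $A$ be the self-adjoint operator given by $Ae_j=\lambda_je_j$, where $cj\le\lambda_j\le Cj$. Write $\|u\|_\alpha=|A^\alpha u|$ for $\alpha\in\R$. For the random variable $\eta=\sum_jb_j\xi_je_j$ we assume:
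\begin{enumerate}
\item[{\bf(H1)}] $\lim_{j\to\infty}\log|b_j|/\log j=-s$ for some $s\in(\frac12,\infty)$;
\item[{\bf(H2)}] the $\xi_j$ are independent, $|\xi_j|\le1$, and $\sigma:=\inf_j{\rm Var}(\xi_j)>0$.
\end{enumerate}
Finitely many $b_j$ are allowed to vanish. Fix
\begin{equation}\label{beta}
\beta=\min\Big\{\frac1{16},\frac{2s-1}{12}\Big\},\quad\text{so that}\quad s\ge\frac12+6\beta,\qquad\sum_j\lambda_j^{4\beta}b_j^2<\infty.
\end{equation}

For a matrix $Q$, let $\|Q\|$ and $\|Q\|_\HS$ be its operator and Hilbert--Schmidt norms, and put
$$\|Q\|_\off=\Big(\sum_{j\ne l}Q_{jl}^2\Big)^{1/2}.$$
Given $S\in C^2(H;H)$, $\LL\ge1$ and $w,\phi\in H$, define
$$I_\LL=\{j:\LL\le\lambda_j\le2\LL\},\qquad Q_\LL(w,\phi)=\big(\<D^2S(w)(e_j,e_l),\phi\>\big)_{j,l\in I_\LL}.$$
Note that $\#I_\LL\le C\LL$. We need three conditions on $S$. They are required for every $R>0$, with constants $c,C$ which may depend on $R$, and with an exponent $\kappa\ge1$ which does not.
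\begin{enumerate}
\item[{\bf(A1)}] $S$, $DS$ and $D^2S$ are bounded on $\{|w|\le R\}$. For any $m\ge1$ there is $C_m>0$ such that, for every $N\ge1$, some orthogonal projection $\pi$ of rank at most $N$ satisfies
$$\sup_{|w|\le R}|S(w)-\pi S(w)|\le C_mN^{-m}.$$
\item[{\bf(A2)}] For $\LL\ge1$, $|\phi|=1$ and $\|w\|_{2\beta},\|w'\|_{2\beta}\le R$,
$$\|Q_\LL(w,\phi)\|\le C\LL^{\beta-1},\qquad\|Q_\LL(w,\phi)-Q_\LL(w',\phi)\|\le C\LL^{\beta-1}\|w-w'\|_{2\beta}.$$
\item[{\bf(A3)}] For $\LL\ge1$, $|\phi|=1$ and $\|w\|_{2\beta}\le R$,
$$\|Q_\LL(w,\phi)\|_\off\ge c\,|DS(w)^*\phi|^\kappa\LL^{-1/2}-C\LL^{-1/2-\beta}.$$
\end{enumerate}
The diagonal has to be excluded in {\bf(A3)}, because $\xi_j^2$ may be constant.

\begin{thm}\label{T3}
Assume {\bf(H1)}, {\bf(H2)} and {\bf(A1)}--{\bf(A3)}. There is $\gamma\in(0,1)$, depending only on $s$ and $\kappa$, with the following property. For every $R>0$ there is $C>0$ such that
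\begin{equation}\label{key}
\big|\E f(S(v+\eta))-\E f(S(v'+\eta))\big|\le C|v-v'|^\gamma\|f\|_\infty+C|v-v'|^{1+\gamma}[f]_1
\end{equation}
whenever $\|v\|_{2\beta},\|v'\|_{2\beta}\le R$ and $f:H\to\R$ is bounded and Lipschitz.
\end{thm}

The proof uses two lemmas on variables $\xi=(\xi_1,\dots,\xi_n)$ satisfying {\bf(H2)}. The first isolates the quadratic part of a function of $\xi$. We use the orthogonal decomposition of Hoeffding (see \cite{ES}), which gives a smaller remainder than Taylor's formula.

\begin{lem}\label{L1}
Let $F\in C^2([-1,1]^n)$ satisfy $\|\nabla^2F(x)-\nabla^2F(x')\|\le L|x-x'|$. Then there are continuous functions $F_j$ on $[-1,1]$ such that
$$F(\xi)=\sum_jF_j(\xi_j)+\sum_{j<l}\partial_j\partial_lF(0)\xi_j\xi_l+Z,\qquad \E Z^2\le144\,n^2L^2.$$
\end{lem}

\begin{proof}
Put $G(x)=F(x)-\sum_{j<l}\partial_j\partial_lF(0)x_jx_l$, and let $\E_j$ denote integration in $\xi_j$ only. The $\E_j$ are commuting orthogonal projections in $L^2$. Hence $G(\xi)$ is the orthogonal sum of the variables
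$$G_U=\prod_{j\in U}(1-\E_j)\prod_{j\notin U}\E_j\,G(\xi),\qquad U\subset\{1,\dots,n\}.$$
The terms with $\#U\le1$ give the $F_j$. The sum $Z$ of the other terms satisfies
$$\E Z^2\le\sum_U\binom{\#U}2\E G_U^2=\sum_{j<l}\E\big|(1-\E_j)(1-\E_l)G(\xi)\big|^2.$$
Now $(1-\E_j)(1-\E_l)G(\xi)$ is an average of mixed second differences. It is bounded by $4\sup|\partial_j\partial_lG(x)|$, where $x$ agrees with $\xi$ outside $\{j,l\}$, and so by
$$4|\partial_j\partial_lF(\xi)-\partial_j\partial_lF(0)|+8\sqrt2L.$$
Since $\|\nabla^2F(\xi)-\nabla^2F(0)\|_\HS^2\le nL^2|\xi|^2\le n^2L^2$, summing the squares proves the lemma.
\end{proof}

\begin{lem}\label{L2}
Let $Q$ be a real symmetric $n\times n$ matrix with $0<\|Q\|\le1$, and let $F_j$ be real measurable functions. Then
$$\Big|\E\exp\Big(\ii\sum_jF_j(\xi_j)+\ii\sum_{j<l}Q_{jl}\xi_j\xi_l\Big)\Big|^4\le\e^{-\sigma^2\|Q\|_\off^2/16}+4n\,\e^{-1/(8\|Q\|^2)}.$$
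\end{lem}

\begin{proof}
Averaging over all subsets, we find $U\subset\{1,\dots,n\}$ such that the block $B=(Q_{jl})_{j\in U,l\notin U}$ satisfies $\|B\|_\HS^2\ge\frac14\|Q\|_\off^2$. Also $\|B\|\le\|Q\|$. The phase is the sum of $\<\xi_U,B\xi_{U^c}\>$, a function of $\xi_U$ and a function of $\xi_{U^c}$.

Let $\tilde\xi$ be the difference of two independent copies of $\xi$, and put $X=\tilde\xi_U$, $X'=\tilde\xi_{U^c}$. Apply the Cauchy--Schwarz inequality in $\xi_U$, and then in the two resulting copies of $\xi_{U^c}$. This removes the two functions, and bounds the left-hand side in the lemma by $\E\e^{\ii\<X,BX'\>}$.

Since $\cos r\le1-r^2/4$ for $|r|\le2$, we have $0\le\E\e^{\ii t\tilde\xi_j}\le\e^{-\sigma t^2/2}$ for $|t|\le1$. Consequently, for a deterministic vector $x$,
\begin{equation}\label{lin}
0\le\E\e^{\ii\<X,x\>}\le\e^{-\sigma|x|^2/2}+{\bf1}_{\{\max_j|x_j|>1\}},
\end{equation}
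and the same holds for $X'$. The rows of $B$ have length at most $\|Q\|$. So \eqref{lin} and Hoeffding's inequality give
$$\E\e^{\ii\<X,BX'\>}\le\E\e^{-\sigma|BX'|^2/2}+2n\,\e^{-1/(8\|Q\|^2)}.$$
Let $\Gamma$ be an independent standard Gaussian vector. By \eqref{lin} for $X'$, the Gaussian tail bound and $\sigma\le1$,
$$\E\e^{-\sigma|BX'|^2/2}=\E\e^{\ii\sqrt\sigma\<B^*\Gamma,X'\>}\le\det(1+\sigma^2BB^*)^{-1/2}+2n\,\e^{-1/(2\|Q\|^2)}.$$
As $\log(1+r)\ge r/2$ on $[0,1]$, the determinant term is at most $\e^{-\sigma^2\|B\|_\HS^2/4}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
It suffices to consider small $\delta:=|v-v'|>0$. Define $\LL$ and $N$ by
\begin{equation}\label{par}
\delta=\LL^{-2s-\frac12-\beta},\qquad N^{3\kappa+3}=\LL^\beta.
\end{equation}
Write $I=I_\LL$. By {\bf(H1)}, $|b_j|=\LL^{-s+o(1)}$ uniformly in $j\in I$ as $\delta\to0$. We condition on $(\xi_j)_{j\notin I}$ and put
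$$w=v+\sum_{j\notin I}b_j\xi_je_j,\qquad\zeta=\sum_{j\in I}b_j\xi_je_j.$$
By \eqref{beta}, the points $w+\sum_{j\in I}b_jx_je_j$ with $|x_j|\le1$ lie in a fixed ball for the norm $\|\cdot\|_{2\beta}$. All estimates below are therefore uniform in the conditioning, and $\E$ denotes integration in $(\xi_j)_{j\in I}$.

{\bf(a)} {\it Reduction to a quadratic form.} We have $|\zeta|\le\LL^{1/2-s+o(1)}\le1/N$ and $\delta\le1/N$. So {\bf(A1)} yields
$$|S(v'+\eta)-S(v+\eta)-DS(w)(v'-v)|\le C\delta(|\zeta|+\delta)\le C\delta/N.$$
Since $\delta$ is a fixed negative power of $N$, {\bf(A1)} also provides a projection $\pi$ of rank $d\in[1,N]$ which moves $S(v+\eta)$ and $S(v'+\eta)$ by at most $\delta/N$. Let
$$y=\pi DS(w)(v'-v),\qquad\text{so that }|y|\le C\delta.$$

Apply Lemma \ref{L1} to $x\mapsto\<S(w+\sum_{j\in I}b_jx_je_j),\phi\>$, with $\phi$ running over an orthonormal basis of $\pi H$. By {\bf(A2)} we may take $L=\LL^{3\beta-1-3s+o(1)}$. Thus $\pi S(v+\eta)=Y+Z$, where
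$$Y=\sum_{j\in I}F_j(\xi_j)+\sum_{j,l\in I,\,j<l}b_jb_l\xi_j\xi_l\,\pi D^2S(w)(e_j,e_l)$$
for some $\pi H$-valued functions $F_j$. Moreover, by \eqref{beta} and \eqref{par},
$$\E|Z|\le\sqrt N\LL^{3\beta-3s+o(1)}\le\delta\sqrt N\LL^{-2\beta+o(1)}\le\delta/N.$$
It follows that $\E|Y|\le C$ and
\begin{equation}\label{red}
\E|S(v+\eta)-Y|+\E|S(v'+\eta)-Y-y|\le C\delta/N.
\end{equation}

{\bf(b)} {\it The characteristic function of $Y$.} We claim that, for $\phi\in\pi H$,
\begin{equation}\label{cf}
\big|\E\e^{\ii\<\phi,Y\>}\big|\le C\LL\e^{-cN^2}\quad\text{if}\quad|\phi|\le N^2/\delta\ \text{ and }\ |\<\phi,y\>|\ge1/N.
\end{equation}
Indeed, $\<\phi,y\>=\<DS(w)^*\phi,v'-v\>$, so such a vector satisfies
$$|DS(w)^*\phi|\ge\frac1{N\delta}\ge N^{-3}|\phi|,\qquad|\phi|\ge\frac c{N\delta}.$$
The variable $\<\phi,Y\>$ has the form considered in Lemma \ref{L2}, with $Q_{jl}=b_jb_lQ_\LL(w,\phi)_{jl}$. By {\bf(A2)},
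$$\|Q\|\le N^2\delta^{-1}\LL^{-2s+\beta-1+o(1)}=N^2\LL^{2\beta-\frac12+o(1)}\le1/N.$$
Since $\LL^{-\beta}=N^{-3\kappa-3}$, the last term in {\bf(A3)}, applied to $\phi/|\phi|$, is negligible. Therefore
$$\|Q\|_\off\ge(N\delta)^{-1}N^{-3\kappa}\LL^{-2s-\frac12+o(1)}=N^2\LL^{o(1)}\ge N.$$
Now \eqref{cf} follows from Lemma \ref{L2}.

{\bf(c)} {\it Approximate invariance under the shift by $y$.} Identify $\pi H$ with $\R^d$. Let $r=\delta/N$, let $\Gamma$ be an independent standard Gaussian vector in $\R^d$, and let $p$ be the density of $Y+r\Gamma$. We write $\hat p(\phi)=\int\e^{\ii\<\phi,x\>}p(x)\,\dd x$. Fix a real Schwartz function $\vartheta$ on $\R$ with $\hat\vartheta=1$ on $[-1,1]$, and set
$$q(x)=\int_\R p(x-tNy)\vartheta(t)\,\dd t.$$
A change of variable gives
\begin{equation}\label{shift}
\|q(\cdot-y)-q\|_{L^1}\le\|\vartheta(\cdot-1/N)-\vartheta\|_{L^1}\le C/N.
\end{equation}

The Fourier transform of $p-q$ equals
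$$\big(1-\hat\vartheta(N\<\phi,y\>)\big)\,\e^{-r^2|\phi|^2/2}\,\E\e^{\ii\<\phi,Y\>}.$$
It vanishes if $|\<\phi,y\>|\le1/N$. For any other $\phi$, either \eqref{cf} applies or $r|\phi|>N$. So its modulus is at most $C\LL\e^{-cN^2}\e^{-r^2|\phi|^2/4}$ everywhere, and Fourier inversion yields
$$\|p-q\|_\infty\le C\LL\e^{-cN^2}r^{-d}.$$
Next, $\int|x|(p(x)+|q(x)|)\,\dd x\le C$, because $\E|Y|$, $r\sqrt d$ and $N|y|$ are bounded. Splitting the integral at $|x|=N$ and using $d\le N$, we obtain
$$\|p-q\|_{L^1}\le C\LL\e^{-cN^2}(2N/r)^N+C/N\le C/N,$$
since $\LL$ and $1/r$ are fixed powers of $N$. Together with \eqref{shift}, this gives $\|p(\cdot-y)-p\|_{L^1}\le C/N$.

Finally, $\E|r\Gamma|\le\delta/\sqrt N$. In view of \eqref{red},
$$\big|\E f(S(v+\eta))-\E f(S(v'+\eta))\big|\le\frac CN\|f\|_\infty+\frac{C\delta}{\sqrt N}[f]_1.$$
By \eqref{par}, $N^{-1/2}=\delta^\gamma$ with $\gamma=\beta/\{(3\kappa+3)(4s+1+2\beta)\}$. Integrating in $(\xi_j)_{j\notin I}$ proves \eqref{key}.
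\end{proof}

\section{Navier--Stokes equations with discrete kicks}

Let $\OO\subset\R^2$ be a bounded domain with $C^\infty$ boundary. Let $H$ be the closure in $L^2(\OO;\R^2)$ of the smooth, compactly supported, divergence-free fields. Let $A$ be the Stokes operator with the no-slip boundary condition, and let $(e_j)$ be any orthonormal eigenbasis, with eigenvalues $0<\lambda_1\le\lambda_2\le\cdots$. Fix $\nu,T>0$ and $h\in H\cap C^\infty(\overline\OO;\R^2)$, and consider
\begin{equation}\label{NS}
\partial_tu-\nu\Delta u+(u\cdot\nabla)u+\nabla p=h,\quad{\rm div}\,u=0,\quad u|_{\partial\OO}=0,\quad u(0)=w\in H.
\end{equation}
Put $S(w)=u(T)$. Let $(\eta_k)$ be independent copies of $\eta=\sum_jb_j\xi_je_j$. The Markov operator of \eqref{chain} is
$$Pf(u)=\E f(S(u)+\eta).$$

We use the following classical facts.
\begin{enumerate}
\item[(i)] One has $cj\le\lambda_j\le Cj$ and $\|u\|_{1/2}=\|\nabla u\|_{L^2}$. For $\alpha\ge0$, the domain $\D(A^\alpha)$ is continuously embedded in the Sobolev space $H^{2\alpha}(\OO;\R^2)$. See \cite{Me,CF}.
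\item[(ii)] The solution of \eqref{NS}, as an element of $C([0,T];H)\cap L^2(0,T;\D(A^{1/2}))$, depends smoothly on $w\in H$, and its derivatives solve the differentiated equations. The solution and its first two derivatives are bounded for $w$ in bounded sets. See \cite{Ku} and \cite[Chapter 2]{KS12}.
\item[(iii)] For every $m\ge1$, $S$ maps bounded subsets of $H$ into bounded subsets of $H^m(\OO;\R^2)\cap\D(A^{1/2})$. See \cite{Gu}.
\end{enumerate}

Under {\bf(H1)} and {\bf(H2)}, the support $\supp\eta$ of the law of $\eta$ is compact. The energy inequality gives
$$|S(u)+y|\le\e^{-\nu\lambda_1T}|u|+C_0,\qquad u\in H,\ y\in\supp\eta.$$
Let $\mathcal B$ be the closed ball in $H$ with centre $0$ and radius $2C_0/(1-\e^{-\nu\lambda_1T})$, and let
$$K=\overline{S(\mathcal B)}+\supp\eta\subset\mathcal B.$$
This set is compact and invariant, and the chain started from $u$ lies in $K$ after at most $C\log(2+|u|)$ steps. In particular, every invariant probability measure is carried by $K$. For uniqueness we impose the usual accessibility condition:
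\begin{enumerate}
\item[{\bf(H3)}] There are $\hat\eta\in\supp\eta$ and $\hat u\in H$ such that every orbit of the map $u\mapsto S(u)+\hat\eta$ converges to $\hat u$.
\end{enumerate}
If $h=0$ and $0$ belongs to the support of every $\xi_j$, then {\bf(H3)} holds with $\hat\eta=\hat u=0$, for all $\nu,T>0$.

\begin{thm}\label{main}
Assume {\bf(H1)} and {\bf(H2)}, and let $\nu,T>0$ be arbitrary.
\begin{enumerate}
\item[{\bf(1)}] On $K$, the operator $P$ satisfies a two-term H\"older estimate whose order $\gamma$ depends only on $s$. Hence $P^2$ is compact on $C^\gamma(K)$, and \eqref{chain} has finitely many ergodic invariant probability measures, with disjoint supports.
\item[{\bf(2)}] If {\bf(H3)} also holds, then \eqref{chain} has a unique invariant probability measure $\mu$ on $H$, and
\begin{equation}\label{mix}
|P^kf(u)-\mu(f)|\le C(1+|u|)\e^{-ck}\big(\|f\|_\infty+[f]_1\big)
\end{equation}
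for all $k\ge0$, $u\in H$ and bounded Lipschitz functions $f$ on $H$.
\end{enumerate}
In particular, \eqref{mix} holds when $h=0$, $b_j=bj^{-s}$ with $b>0$ and $s>\frac12$, and the $\xi_j$ take the values $0$ and $1$ with probability $\frac12$.
\end{thm}

The main task is to verify {\bf(A3)}. Define
$$m(y,z,g)=\int_\OO y\cdot\big(\nabla g+(\nabla g)^{\sf T}\big)z\,\dd x,\qquad M_\LL(g)=\big(m(e_j,e_l,g)\big)_{j,l\in I_\LL}.$$
By Theorem \ref{TA} in the Appendix, the leading part of $Q_\LL(w,\phi)$ is obtained by multiplying the entries of $M_\LL(DS(w)^*\phi)$ by numbers of order $\LL^{-1}$. We must therefore show that $M_\LL(g)$ is far from diagonal. The eigenfunctions are not explicit, but a diagonal matrix commutes with $A$, and the commutator can be tested on plane waves cut off inside $\OO$.

\begin{lem}\label{L3}
Let $\kappa=218$. For every $R>0$ there are $c,C>0$ such that
$$\|M_\LL(g)\|_\off\ge c\,|g|^\kappa\LL^{1/2}-C\LL^{1/4},\qquad\LL\ge1,\ \|g\|_{3/4}\le R.$$
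\end{lem}

\begin{proof}
We complexify $H$, taking $\<y,z\>$ and $m(y,z,g)$ conjugate linear in $z$. Let $\Pi$ be the orthogonal projection onto the span of $\{e_j:j\in I_\LL\}$. Regard $M=M_\LL(g)$ and its off-diagonal part $O$ as self-adjoint operators on $H$ which vanish on $\ker\Pi$. Thus $\<My,z\>=m(\Pi y,\Pi z,g)$. By (i) and the Sobolev embedding, $\|\nabla g\|_{L^4}\le C$ and $\|\Pi z\|_{L^4}\le C\LL^{1/4}|z|$.

{\bf(a)} {\it Localized waves.} Let $\mathcal A=\{\kk\in\R^2:\frac54\LL\le|\kk|^2\le\frac74\LL\}$. For $\kk\in\mathcal A$, put $\theta=\kk/|\kk|$, $\theta^\perp=(-\theta_2,\theta_1)$ and $\partial_\theta=\theta\cdot\nabla$, and write $\nabla^\perp=(-\partial_2,\partial_1)$. For $\chi\in C_c^\infty(\OO;\mathbb C)$, define
$$z[\chi]=\frac{\nabla^\perp(\chi\e^{\ii\kk\cdot x})}{\ii|\kk|}=\e^{\ii\kk\cdot x}\Big(\chi\theta^\perp+\frac{\nabla^\perp\chi}{\ii|\kk|}\Big).$$
This field is divergence-free and compactly supported. So $Az[\chi]=-\Delta z[\chi]$, and
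\begin{equation}\label{quasi}
(A-|\kk|^2)z[\chi]=|\kk|\,z[\chi^\#],\qquad\chi^\#:=-2\ii\partial_\theta\chi-|\kk|^{-1}\Delta\chi.
\end{equation}
Eigenvalues outside $[\LL,2\LL]$ are at distance at least $\LL/4$ from $|\kk|^2$. Hence
$$|(1-\Pi)z[\chi]|\le C\LL^{-1/2}\|\chi\|_{C^3}.$$
We remove the two projections in $m(\Pi z[\chi],\Pi z[\chi'],g)$ by H\"older's inequality with exponents $2,4,4$. This gives
\begin{equation}\label{symbol}
\Big|\<Mz[\chi],z[\chi']\>+2\int_\OO\chi\overline{\chi'}\,\theta\cdot\partial_\theta g\,\dd x\Big|\le C\LL^{-1/4}\|\chi\|_{C^3}\|\chi'\|_{C^3},
\end{equation}
where we used that $\theta^\perp\cdot(\nabla g+(\nabla g)^{\sf T})\theta^\perp=-2\theta\cdot\partial_\theta g$, since ${\rm div}\,g=0$.

{\bf(b)} {\it The commutator.} Let $f\in C_c^\infty(\OO;\R^2)$, and let $\chi_2\in C_c^\infty(\OO;\R)$ be equal to $1$ near $\supp f$. Put $\chi_1=\theta\cdot f$, $W=\|f\|_{C^5}+\|\chi_2\|_{C^5}$ and
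$$J(\kk)=\<Mz[\chi_1^\#],z[\chi_2]\>-\<Mz[\chi_1],z[\chi_2^\#]\>.$$
As $\chi_2^\#=0$ on $\supp f$, \eqref{symbol} implies
\begin{equation}\label{J1}
\Big|J(\kk)-4\ii\int_\OO(\theta\cdot\partial_\theta f)(\theta\cdot\partial_\theta g)\,\dd x\Big|\le CW^2\LL^{-1/4}.
\end{equation}
On the other hand, \eqref{quasi} shows that $|\kk|J(\kk)=\<(MA-AM)z[\chi_1],z[\chi_2]\>$. The diagonal part of $M$ commutes with $A$, so $M$ may be replaced by $O$ in the definition of $J$. Therefore
\begin{equation}\label{J2}
|J(\kk)|\le CW\big(|Oz[\chi_1]|+|Oz[\chi_2]|\big).
\end{equation}

For $n=1,2$ we have $|Oz[\chi_n]|^2=\sum_j|\<z[\chi_n],Oe_j\>|^2$. Each $\<z[\chi_n],Oe_j\>$ is a combination, with bounded coefficients, of a bounded number of Fourier transforms evaluated at $\kk$. The transformed functions are products of a component of $Oe_j$ with a component of $f$, $\nabla f$, $\chi_2$ or $\nabla\chi_2$. They do not depend on $\kk$, so Plancherel's theorem yields
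\begin{equation}\label{J3}
\int_{\mathcal A}|Oz[\chi_n]|^2\,\dd\kk\le CW^2\|O\|_\HS^2.
\end{equation}

We now average \eqref{J1} over $\mathcal A$, whose area is $\pi\LL/2$. The direction $\theta$ is then uniform on the unit circle, and the mean of $\theta_i\theta_j\theta_k\theta_l$ is $\frac18(\delta_{ij}\delta_{kl}+\delta_{ik}\delta_{jl}+\delta_{il}\delta_{jk})$. Integrating by parts and using ${\rm div}\,g=0$, we find that the integral in \eqref{J1} has mean $\frac18\int_\OO\nabla f:\nabla g\,\dd x$. Thus \eqref{J1}--\eqref{J3} lead to
\begin{equation}\label{test}
\Big|\int_\OO\nabla f:\nabla g\,\dd x\Big|\le CW^2\big(\LL^{-1/2}\|O\|_\HS+\LL^{-1/4}\big).
\end{equation}

{\bf(c)} {\it Choice of $f$.} Let $\tau=|g|>0$, and note that $\tau\le C$. Let $g_L$ be the projection of $g$ onto the modes with $\lambda_j\le L$, where $L=C_1\tau^{-2}$. For $C_1$ large we have $L\ge1$ and $|g-g_L|^2\le\tau^2/2$, so that
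$$\int_\OO\nabla g_L:\nabla g\,\dd x=\|g_L\|_{1/2}^2\ge\lambda_1\tau^2/2.$$
By (i), $\|g_L\|_{C^5}\le C|A^4g_L|\le C\tau^{-8}$.

For small $\ell>0$, take a smooth function $\omega_\ell$ which vanishes within distance $\ell$ of $\partial\OO$, equals $1$ at distance at least $2\ell$, and satisfies $\|\omega_\ell\|_{C^i}\le C\ell^{-i}$ for $0\le i\le5$. Put $f=\omega_\ell g_L$ and $\chi_2=\omega_{\ell/3}$. Since $g_L=0$ on $\partial\OO$,
$$\|\nabla(f-g_L)\|_{L^2}\le C\ell^{1/2}\|g_L\|_{C^1}\le C\ell^{1/2}\tau^{-8}.$$
If $\ell=c_1\tau^{20}$ with $c_1$ small, the left-hand side of \eqref{test} is at least $\lambda_1\tau^2/4$, while $W\le C\tau^{-108}$. Hence $c\tau^{218}\le\LL^{-1/2}\|O\|_\HS+\LL^{-1/4}$, which is the assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We check the assumptions of Theorem \ref{T3}. The first part of {\bf(A1)} is contained in (ii). By extension to a torus and truncation of the Fourier series, a bounded subset of $H^{2m}(\OO;\R^2)$ lies within $L^2$-distance $CN^{-m}$ of a subspace of dimension at most $N$. Projecting this subspace orthogonally onto $H$ does not increase its distance from elements of $H$. So the second part of {\bf(A1)} follows from (iii).

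Condition {\bf(A2)} is part of Theorem \ref{TA}. In the notation of that theorem, $\|Q^0\|_\off\ge c\LL^{-1}\|M_\LL(g)\|_\off$ with $g=DS(w)^*\phi$. Hence Lemma \ref{L3} and \eqref{lead} give
$$\|Q_\LL(w,\phi)\|_\off\ge c|g|^\kappa\LL^{-1/2}-C\LL^{-3/4}-C\LL^{-1/2-\beta},$$
and {\bf(A3)} follows.

A real Lipschitz function $f$ on $K$ extends to $H$ with the same values of $\|f\|_\infty$ and $[f]_1$. Put $\bar f(x)=\E f(x+\eta)$. Then
$$P^2f(u)=\E\bar f\big(S(S(u)+\eta)\big).$$
The map $S$ is Lipschitz on $K$, and $S(K)$ is bounded for the norm $\|\cdot\|_{2\beta}$. Thus $P$ is bounded on $C^\gamma(K)$, and \eqref{key} with $v=S(u)$, $v'=S(u')$ gives \eqref{TH}. Assertion {\bf(1)} now follows from Theorem \ref{T2}.

Under {\bf(H3)}, the $k$th iterate of $u\in K$ under $S(\cdot)+\hat\eta$ belongs to $\supp P^k(u,\cdot)$ and converges to $\hat u$. So Theorem \ref{T2}{\bf(3)} gives uniqueness, and \eqref{mix} for $u\in K$. A trajectory from $u\in H$ enters $K$ within $C\log(2+|u|)$ steps. By the Markov property, \eqref{mix} holds on $H$ after decreasing $c$.
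\end{proof}

\begin{rem}
Theorem \ref{main} also holds on a flat two-dimensional torus, for fields with zero mean. Only step {\bf(c)} of Lemma \ref{L3} changes: use a fixed partition of unity to write $g_L$ as a finite sum of fields supported in discs, and apply \eqref{test} to each of them.
\end{rem}

\begin{rem}
For symmetric signs $\xi_j=\pm1$, assertion {\bf(1)} holds as stated. In this case $0\notin\supp\eta$, and we claim uniqueness only when {\bf(H3)} is satisfied. The proof uses modes of arbitrarily high frequency. It does not cover kicks with finitely many non-zero $b_j$, or amplitudes decaying faster than every power.
\end{rem}

\appendix
\section{Appendix}

Here we estimate the second derivative of the Navier--Stokes flow on a spectral band. The notation is that of Section 4.

\begin{thm}\label{TA}
Let $\beta\in(0,\frac1{16}]$. Then $S$ satisfies {\bf(A2)}. Moreover, for every $R>0$ there is $C>0$ such that, for $\LL\ge1$, $|\phi|=1$ and $\|w\|_{2\beta}\le R$, the field $g=DS(w)^*\phi$ satisfies $\|g\|_{3/4}\le C$ and
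\begin{equation}\label{lead}
\|Q_\LL(w,\phi)-Q^0\|_\HS\le C\LL^{-\frac12-\beta},\qquad Q^0_{jl}:=m(e_j,e_l,g)\int_0^T\e^{-\nu(\lambda_j+\lambda_l)t}\,\dd t.
\end{equation}
\end{thm}

\begin{proof}
Put $a=2\beta$, and define $F(y,z)$ by $\<F(y,z),g\>=m(y,z,g)$. After an integration by parts, \eqref{NS} reads
$$\partial_tu+\nu Au=\tfrac12F(u,u)+h.$$
Let $\alpha,\alpha'\ge0$ with $0<\alpha+\alpha'<\frac12$. By (i), the Sobolev embedding and H\"older's inequality with exponents $\frac2{1-2\alpha}$, $\frac2{1-2\alpha'}$, $\frac1{\alpha+\alpha'}$,
\begin{equation}\label{tri}
|m(y,z,g)|\le C\|y\|_\alpha\|z\|_{\alpha'}\|g\|_{1-\alpha-\alpha'}.
\end{equation}
We combine this with $\|A^\alpha\e^{-\nu tA}\|\le Ct^{-\alpha}$ for $\alpha\ge0$.

Write $G_\alpha(t)=t^{\alpha-1}$ for $\alpha\in(0,1)$, and let $*$ denote convolution on $[0,T]$, so that $G_\alpha*G_{\alpha'}\le CG_\alpha$. We shall use the singular Gronwall lemma \cite[Lemma 7.1.1]{He}: for non-negative integrable functions $\varphi,\varphi_0$,
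$$\varphi\le\varphi_0+CG_\alpha*\varphi\quad\text{implies}\quad\varphi\le\varphi_0+C'G_\alpha*\varphi_0.$$
Below, a prime marks quantities associated with a second initial value $w'$, where $\|w'\|_a\le R$. We set $\varepsilon=\|w-w'\|_a$.

{\bf(a)} {\it The solution.} Test the equation with $A^{2a}u$, as usual on Galerkin approximations. H\"older's inequality with exponents $\frac2{1-2a}$, $2$, $\frac1a$ gives
$$\frac12\frac{\dd}{\dd t}\|u\|_a^2+\nu\|u\|_{a+1/2}^2\le C\big(\|u\|_a\|u\|_{1/2}+1\big)\|u\|_{a+1/2}.$$
Since $\int_0^T\|u\|_{1/2}^2\,\dd t\le C$, the norm $\|u(t)\|_a$ is bounded. The difference $u-u'$ solves the Stokes equation with right-hand side $\frac12F(u+u',u-u')$. By Duhamel's formula and \eqref{tri} with $\alpha=\alpha'=a$,
$$\|u-u'\|_a\le\varepsilon+CG_a*\|u-u'\|_a.$$
Consequently,
\begin{equation}\label{ub}
\|u(t)\|_a\le C,\qquad\|u(t)-u'(t)\|_a\le C\varepsilon,\qquad t\in[0,T].
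\end{equation}

{\bf(b)} {\it The linearized equation.} Put $B_t=F(u(t),\cdot)$. By \eqref{tri} and \eqref{ub},
\begin{equation}\label{Bb}
\|B_ty\|_{a-1}\le C|y|,\qquad\|(B_t-B_t')y\|_{a-1}\le C\varepsilon|y|.
\end{equation}
Let $z$ be a unit vector in the span of $\{e_j:j\in I_\LL\}$. The derivative $z(t)$ of $u(t)$ in the direction $z$ satisfies
$$z(t)=\e^{-\nu tA}z+r(t),\qquad r(t):=\int_0^t\e^{-\nu(t-\tau)A}B_\tau z(\tau)\,\dd\tau.$$
Let $E(t)=\e^{-\nu\LL t}$. Then $|z(\cdot)|\le E+CG_a*|z(\cdot)|$, and so $|z(\cdot)|\le E+CG_a*E$. Inserting this into the definition of $r$, and using $a-\beta=\beta$, we obtain
$$|r|\le CG_a*E,\qquad\|r\|_\beta\le CG_\beta*E.$$
Similarly, by \eqref{Bb}, for $\alpha\in\{0,\beta\}$,
$$\|z(\cdot)-z'(\cdot)\|_\alpha\le CG_{a-\alpha}*\big(|z(\cdot)-z'(\cdot)|+\varepsilon|z'(\cdot)|\big).$$
Hence $z(\cdot)-z'(\cdot)$ obeys the same two bounds as $r$, with an extra factor $\varepsilon$.

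By scaling, $(G_\alpha*E)(t)\le C\LL^{-\alpha}(1+\LL t)^{\alpha-1}$. With $\varrho(t)=(1+\LL t)^{a-1}$, we conclude that, for $\alpha\in\{0,\beta\}$,
\begin{equation}\label{zb}
\begin{gathered}
\|z(t)\|_\alpha+\|\e^{-\nu tA}z\|_\alpha\le C\LL^\alpha\varrho(t),\qquad|r(t)|\le C\LL^{-2\beta}\varrho(t),\\
\|z(t)-z'(t)\|_\alpha\le C\varepsilon\LL^\alpha\varrho(t).
\end{gathered}
\end{equation}

{\bf(c)} {\it The adjoint equation.} By \eqref{Bb}, $|B_t^*y|\le C\|y\|_{1-\beta}$ and $|(B_t-B_t')^*y|\le C\varepsilon\|y\|_{1-\beta}$. Successive approximation therefore gives a solution of
$$\psi(t)=\e^{-\nu(T-t)A}\phi+\int_t^T\e^{-\nu(\tau-t)A}B_\tau^*\psi(\tau)\,\dd\tau.$$
The singular Gronwall lemma, in reversed time and with the kernel $G_\beta$, shows that
\begin{equation}\label{pb}
\|\psi(t)\|_{1-\beta}\le C(T-t)^{\beta-1},\qquad\|\psi(t)-\psi'(t)\|_{1-\beta}\le C\varepsilon(T-t)^{\beta-1}.
\end{equation}
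From $\psi(0)-\psi(t)=(\e^{-\nu tA}-1)\psi(t)+\int_0^t\e^{-\nu\tau A}B_\tau^*\psi(\tau)\,\dd\tau$ and $1-\beta\ge\frac34$, we also get
\begin{equation}\label{pt}
\|\psi(t)-\psi(0)\|_{1/2}\le Ct^{1/4}(T-t)^{\beta-1}.
\end{equation}

Let $y\in C([0,T];H)$ solve $\partial_ty+\nu Ay=B_ty+\Phi$, where $\|\Phi(t)\|_{\beta-1}$ is bounded. Duhamel's formula and Fubini's theorem give
$$\<y(T),\phi\>=\<y(0),\psi(0)\>+\int_0^T\<\Phi(t),\psi(t)\>\,\dd t.$$
Taking $\Phi=0$, we find $\psi(0)=DS(w)^*\phi=g$, so that $\|g\|_{3/4}\le C$. Now let $z_1,z_2$ be unit vectors in the band. The second derivative of $u(t)$ in these directions solves the equation with $y(0)=0$ and $\Phi(t)=F(z_1(t),z_2(t))$. Thus
\begin{equation}\label{hess}
\<D^2S(w)(z_1,z_2),\phi\>=\int_0^Tm(z_1(t),z_2(t),\psi(t))\,\dd t.
\end{equation}

{\bf(d)} {\it The Hessian.} Since $2-2a>1$,
\begin{equation}\label{int}
\int_0^T\varrho(t)^2(T-t)^{\beta-1}\,\dd t\le C\LL^{-1}.
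\end{equation}
Estimate \eqref{hess} by \eqref{tri} with $(\alpha,\alpha')=(\beta,0)$. By \eqref{zb}, \eqref{pb} and \eqref{int}, its modulus is at most $C\LL^{\beta-1}$. Changing $w$ to $w'$ in the three arguments, one at a time, alters it by at most $C\varepsilon\LL^{\beta-1}$. This proves {\bf(A2)}.

Next, replace $z_1(t)$ and $z_2(t)$ in \eqref{hess} by $\e^{-\nu tA}z_1$ and $\e^{-\nu tA}z_2$. In each of the two error terms we measure the remainder $r$ in $H$ and the other argument in $\|\cdot\|_\beta$. By \eqref{zb}, \eqref{pb} and \eqref{int}, the error is at most $C\LL^{-1-\beta}$. As $\#I_\LL\le C\LL$, the matrix
$$Q^1_{jl}=\int_0^T\e^{-\nu(\lambda_j+\lambda_l)t}m(e_j,e_l,\psi(t))\,\dd t$$
satisfies $\|Q_\LL(w,\phi)-Q^1\|_\HS\le C\LL^{-1/2-\beta}$.

Finally, Agmon's inequality gives $\|z\|_{L^\infty}^2\le C|z||Az|\le C\LL|z|^2$ on the band, and hence $\sum_{j\in I_\LL}|e_j(x)|^2\le C\LL$ for all $x\in\OO$. By Bessel's inequality, for $y\in\D(A^{1/2})$,
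$$\|M_\LL(y)\|_\HS^2\le\sum_{j\in I_\LL}\big\|(\nabla y+(\nabla y)^{\sf T})e_j\big\|_{L^2}^2\le C\LL\|y\|_{1/2}^2.$$
Taking $y=\psi(t)-\psi(0)$ and using \eqref{pt}, we arrive at
$$\|Q^1-Q^0\|_\HS\le C\LL^{1/2}\int_0^T\e^{-2\nu\LL t}t^{1/4}(T-t)^{\beta-1}\,\dd t\le C\LL^{-3/4}.$$
This proves \eqref{lead}.
\end{proof}

\end{document}
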